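\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{ques*}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem*}{Remark}

\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\PIP}{PIP}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Finite generation for Thurston's two-dimensional Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20E32, 57Q15, 14E07}
\keywords{Thompson groups, piecewise integral projective homeomorphisms, finite generation, simple groups, mutations}

\begin{document}

\begin{abstract}
Thurston described Thompson's groups $F$ and $T$ by piecewise integral projective homeomorphisms, and his definition makes sense in every dimension. We prove that the resulting groups are finitely generated for the triangle and for every closed surface. For the sphere, the group consists of the piecewise linear automorphisms of $\BZ^3$. We show that it is generated by $\GL_3(\BZ)$ and a single mutation, and that its orientation preserving subgroup is simple. In particular, every piecewise linear automorphism of $\BZ^3$ is the tropicalization of a birational map.
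\end{abstract}

\maketitle

\section*{Introduction}

Thompson's groups $F$ and $T$ are usually defined by dyadic piecewise linear maps. Thurston found a second description, recorded in \cite[\S 7]{CFP96}. Consider the homeomorphisms of $\BR^{n+1}$ which agree with an element of $\GL_{n+1}(\BZ)$ on each cone of some finite rational fan. They act on the sphere of rays and form the group $\PIP(S^n)$ of \emph{piecewise integral projective} homeomorphisms. Using the positive orthant in place of $\BR^{n+1}$ gives the group $\PIP(\Delta_n)$ of the simplex. Then $\PIP^+(\Delta_1)\cong F$ and $\PIP^+(S^1)\cong T$, so these groups are natural candidates for Thompson groups of higher dimensional manifolds. They also occur elsewhere. The group $\PIP(S^n)$ is the automorphism group of the free abelian lattice-ordered group of rank $n+1$ \cite{Bey77}, and Panti studied $\PIP(\Delta_n)$ as an automorphism group in many-valued logic \cite{Pan07}. Tropicalizations of positive birational maps of a torus lie in $\PIP(S^n)$ as well.

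For $n=1$ the groups are well understood. Both $F$ and $T$ are of type $F_\infty$ \cite{Bro87}, and $T$ is simple \cite{CFP96}. Usnich related $T$ to the symplectic birational maps of the plane, using that it is generated by $\SL_2(\BZ)$ and one mutation \cite{Usn06}, and Blanc proved the birational counterpart of this fact \cite{Bla13}. The usual arguments for $F$ and $T$ encode unimodular subdivisions of an interval by binary trees. Subdivisions of a triangle have no such encoding, and we have found no answer in the literature to the following question for any $n\geq 2$.

\begin{ques*}
Are the groups $\PIP(\Delta_n)$ and $\PIP(S^n)$ finitely generated?
\end{ques*}

We settle it for $n=2$. The definition of $\PIP$ extends to any finite simplicial complex, and our first result covers all closed surfaces.

\begin{thm*}[\ref{thm-fg}]
Let $\Sigma$ be a triangulated disk or a triangulated closed surface. Then $\PIP(\Sigma)$ is finitely generated. In particular, so are $\PIP(\Delta_2)$ and $\PIP(S^2)$.
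\end{thm*}

For the sphere we can name the generators. Let $\mu$ be the \emph{mutation}
\[ \mu(x,y,z)=(x+\max(0,y),\,y,\,z). \]

\begin{thm*}[\ref{thm-gen}, \ref{thm-simple}]
The group $\PIP(S^2)$ is generated by $\GL_3(\BZ)$ and $\mu$. Its orientation preserving subgroup $\PIP^+(S^2)$ is generated by $\SL_3(\BZ)$ and $\mu$, and is simple.
\end{thm*}

\begin{rem*}
\begin{enumerate}
\item The second theorem is a tropical Noether--Castelnuovo theorem in dimension three. By contrast, the Cremona group of $\mathbb P^3$ is not generated by maps of bounded degree \cite{Pan99}. It follows from the theorem that each element of $\PIP^+(S^2)$ lifts to a volume preserving birational map (Corollary \ref{cor-trop}).
\item Nariman proved that the identity component of the group of all PL homeomorphisms of a surface is simple \cite{Nar22}. That group is uncountable, and neither simplicity statement follows formally from the other.
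\item We do not decide whether our groups are finitely presented, and we do not answer the question for $n\geq 3$.
\end{enumerate}
\end{rem*}

Our strategy has parallels in the work of Skipper and Wu on ribbon Higman--Thompson groups \cite{SkW21}, which builds on \cite{SzW19} and \cite{BFM+16}. They realize a Thompson-like group on a surface and study the complex of pairwise disjoint pieces that can be split off. Counting provides a piece disjoint from the given ones, vertices which are not adjacent are compared through their mutual link, and self-similarity identifies models of different sizes. We take similar steps for marked triangulations, with vertex stars and boundary triangles as the pieces. Only path connectivity is needed. The passage from connectivity to finite generation follows Brown \cite{Bro87}, and the passage from a shelling to a sequence of flips follows Pachner \cite{Pac91}. The one deep result that we quote is toric weak factorization.

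\subsection*{Outline of paper}
Section \ref{sec-tools} collects three lemmas on graphs. In Section \ref{sec-groups}, we define the groups and the elementary moves. In Section \ref{sec-fg}, we build the graph of marked triangulations and prove finite generation. Section \ref{sec-sphere} treats the sphere and does not depend on Section \ref{sec-fg}.

\subsection*{Notation and convention}
Surfaces are connected but need not be orientable. Triangulations are finite simplicial complexes. The degree of a vertex is its number of neighbors. A \emph{wheel} is the cone on a cycle, which we call its \emph{rim}. The wheel whose rim has length $k$ is $W_k$. Maps are composed from right to left.

\section{Connectivity Tools}\label{sec-tools}

This section contains the graph theoretic input for Section \ref{sec-fg}. The first statement is standard; see \cite{Bro87} for the general criterion.

\begin{lem}\label{lem-action}
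A group which acts on a nonempty connected graph with finite vertex stabilizers and finitely many orbits of vertices and edges is finitely generated.
\end{lem}

\subsection{Removing peaks}
Let $X$ be a graph whose vertices have heights in $\mathbb N$, such that the heights of adjacent vertices differ by one. Write $X_{\leq N}$ for the subgraph spanned by the vertices of height at most $N$. The \emph{descending link} of a vertex $x$ is the graph on the lower neighbors of $x$ in which two are joined if they have a common lower neighbor.

\begin{lem}\label{lem-peak}
If $X$ is connected and every vertex of height greater than $N$ has connected descending link, then $X_{\leq N}$ is connected.
\end{lem}

\begin{proof}
Join two vertices of $X_{\leq N}$ by a path, and let $x$ be a highest vertex on it. Suppose that its height exceeds $N$. The vertices before and after $x$ lie in its descending link. A path between them in that link gives a detour in $X$ through vertices lower than $x$. This reduces the number of times the maximal height is attained, and we repeat.
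\end{proof}

\subsection{Crossing triangles}
Let $\Lambda$ be a simple graph embedded in a closed surface $S$. Call a vertex $v$ \emph{obstructed} if there are two $3$-cycles of $\Lambda$ which meet only at $v$ and cross there. The next lemma is in the spirit of the finiteness of irreducible triangulations \cite{BE89}.

\begin{lem}\label{lem-obstructed}
There are at most $42\,|H_1(S;\BZ/2)|^2$ obstructed vertices of degree at most $6$.
\end{lem}

\begin{proof}
Suppose there are more. At least one seventh of them can be chosen pairwise nonadjacent. By the pigeonhole principle we find seven pairwise nonadjacent vertices $v_i$, with crossing cycles $\alpha_i,\beta_i$, such that the classes $[\alpha_i],[\beta_i]\in H_1(S;\BZ/2)$ do not depend on $i$. Then $\alpha_i\cdot\beta_j=1$, so $\alpha_i$ and $\beta_j$ share a vertex for all $i,j$.

Let $A_i$ and $B_i$ be the pairs of vertices of $\alpha_i$ and $\beta_i$ other than $v_i$. Then $A_i\cap B_i=\emptyset$. For $i\neq j$, the vertex shared by $\alpha_i$ and $\beta_j$ is neither $v_i$ nor $v_j$, so $A_i\cap B_j\neq\emptyset$. Bollob\'as's inequality \cite{Bol65} says that a system of $2$-element sets with these two properties has at most $\binom42=6$ indices, a contradiction.
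\end{proof}

\section{Piecewise integral projective groups}\label{sec-groups}

We now define the groups for arbitrary complexes and describe the moves from which their elements are built.

\subsection{PIP maps}
Let $K$ be a finite simplicial complex with vertex set $V$. Identify $V$ with the standard basis of $\BR^V$, and let $C(K)\subset\BR^V$ be the union of the cones spanned by the simplices of $K$.

\begin{defn}
A \emph{PIP map} $K\to K'$ is a homeomorphism $C(K)\to C(K')$ which is bijective on integer points and linear on each cone of some finite rational subdivision. The PIP maps $K\to K$ form the group $\PIP(K)$.
\end{defn}

For a simplex we recover $\PIP(\Delta_n)$. For the boundary of the cross-polytope, $C(K)$ is identified with $\BR^{n+1}$ and we recover $\PIP(S^n)$. A PIP map between subcomplexes which is the identity where they meet the rest of the complex will be extended by the identity without comment.

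A fan is \emph{unimodular} if each of its cones is spanned by part of a lattice basis. A unimodular subdivision of $C(K)$ is itself a simplicial complex $L$, and the identity defines a PIP map $K\to L$. There are two basic examples on a surface. We \emph{bisect} an edge $ab$ by inserting the vertex $a+b$ and cutting each triangle at $ab$ in two. We \emph{star} a triangle $abc$ by inserting $a+b+c$ and cutting the triangle in three. Listing the resulting triangles shows that
\begin{equation}\label{eq-square}
\text{(star $abc$, then bisect $ab$)}=\text{(bisect $ab$, then bisect the edge from $a+b$ to $c$)}.
\end{equation}

The following theorem is due to Danilov in dimension three and to Morelli and W{\l}odarczyk in general.

\begin{thm}[\cite{Dan82,Mor96,Wlo97,AMR99}]\label{thm-wf}
Any two unimodular fans with the same support are connected by a finite sequence of star subdivisions and inverse star subdivisions, each taken at the sum of the primitive generators of a cone.
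\end{thm}

\begin{cor}\label{cor-wf}
Every PIP map between triangulated surfaces is a composition of bisections, inverses of bisections and simplicial isomorphisms.
\end{cor}

\begin{proof}
Let $f:K\to K'$ be a PIP map. Every rational fan has a unimodular subdivision \cite[\S 2.6]{Ful93}. So there is a unimodular subdivision $L$ of $K$ such that $f$ maps each cone of $L$ linearly into a cone of $K'$. As $f$ is bijective on integer points, $f(L)$ is a unimodular subdivision of $K'$. Apply Theorem \ref{thm-wf} to $K,L$ and to $K',f(L)$, and use \eqref{eq-square} to eliminate the starred triangles.
\end{proof}

\subsection{Flips and twists}
Let $Q=abc\cup acd$ be a quadrilateral with diagonal $ac$. Bisecting $ac$ gives a PIP map $\beta_{ac}:Q\to W_4$. The other triangulation of the quadrilateral maps to $W_4$ by $\beta_{bd}$. The \emph{flip} of $ac$ is the PIP map $\beta_{bd}^{-1}\beta_{ac}$. It is the identity on the boundary, and its inverse is the flip of $bd$.

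\begin{defn}
The \emph{twist} along a path $b,v,d$ is the PIP map of this path sending $b,\ b+v,\ v,\ d$ to $b,\ v,\ v+d,\ d$, and linear in between. If $W_4$ has center $v$ and rim $a,b,c,d$, the twist extends linearly to $W_4$ by fixing $a$ and $c$. The four maps of $W_4$ obtained in this way are also called twists. They are the identity on the rim.
\end{defn}

\begin{lem}\label{lem-Q}
Let $\beta':Q\to W_4$ be the map which stars $abc$ and then flips $ac$. Then $\beta'=\tau\beta_{ac}$ for a twist $\tau$.
\end{lem}

\begin{proof}
Star $abc$ at $x$ and bisect $ac$ at $m$. The result $Y$ is the join of the path $b,x,m,d$ with the two points $a,c$. By definition $\beta'$ is the composition of $Q\to Y$ with the map $Y\to W_4$ which makes $x$ the center and sends $m$ to $x+d$. By \eqref{eq-square}, $\beta_{ac}$ is the composition of $Q\to Y$ with the map which makes $m$ the center and sends $x$ to $b+m$. These two maps $Y\to W_4$ differ by the twist along the path from $b$ to $d$.
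\end{proof}

\section{Marked triangulations and finite generation}\label{sec-fg}

Throughout this section, $\Sigma$ is a triangulated disk or closed surface. We construct a graph on which $\PIP(\Sigma)$ acts and show that its descending links are eventually connected.

\subsection{The graph of marked triangulations}
A \emph{marked triangulation} is a triangulated surface $K$ with a PIP map $K\to\Sigma$, taken up to simplicial isomorphism over $\Sigma$. Its \emph{height} is its number of vertices. The group $\PIP(\Sigma)$ acts by postcomposition. The stabilizer of $K$ is its finite group of simplicial automorphisms, and marked triangulations with isomorphic underlying complexes lie in one orbit.

Let $v$ be a vertex of $K$ with $3\leq\deg v\leq6$. List its neighbors in order as $w_0,\dots,w_k$. They form a cycle if $v$ is interior, and a path if $v$ is on the boundary. Choose $j$ with $0<j<k$. Delete $v$, and fill the polygon $w_0\cdots w_k$ with triangles having $w_j$ as a vertex. The \emph{new edges} are the diagonals at $w_j$, together with $w_0w_k$ if $v$ is on the boundary. Suppose that no new edge is already in $K$, and that $K$ is not the boundary of a tetrahedron. Then the result is a triangulation $K'$.

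We define a PIP map $K\to K'$ supported in the star of $v$. If $v$ is interior of degree $3$, we undo a starring. Otherwise, we flip edges at $v$ one at a time, so that each flip produces an edge at $w_j$. We stop when $v$ has degree $4$, or degree $3$ if it is on the boundary, and then undo a bisection to remove $v$. Any such map is called a \emph{reduction at $v$}. It turns a marking of $K$ into a marking of $K'$.

\begin{defn}
Let $X$ be the graph whose vertices are the marked triangulations and whose edges are the reductions.
\end{defn}

The inverse of a bisection is a reduction, so $X$ is connected by Corollary \ref{cor-wf}. Each triangulation has finitely many reductions. Hence $\PIP(\Sigma)$ has finitely many orbits of vertices and edges in each $X_{\leq N}$.

\subsection{Connectivity of the descending links}
The main point is that a large triangulation always has room for one more reduction.

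\begin{prop}\label{prop-room}
There is a number $N$, depending only on $\Sigma$, with the following property. If $K$ has height greater than $N$ and $Z$ is a set of at most $14$ vertices of $K$, then there is a reduction at a vertex outside $Z$, none of whose new edges has both ends in $Z$.
\end{prop}

\begin{proof}
Call $v$ \emph{small} if $3\leq\deg v\leq6$. Call a small vertex \emph{good} if it is interior, or if it is on the boundary and $w_0w_k$ is not an edge of $K$. We first show that the number of good vertices tends to infinity with the height. Euler's formula gives
\begin{equation}\label{eq-euler}
\sum_{v\text{ interior}}(\deg v-6)+\sum_{v\text{ on the boundary}}(\deg v-4)=-6\chi(\Sigma).
\end{equation}
Vertices of degree $2$ lie on the boundary, and no two are adjacent unless $K$ is a single triangle. So they make up at most half of the boundary vertices. Let $M$ be the number of vertices of degree at least $3$, which is at least half of the height. By \eqref{eq-euler}, the sum of $\deg v-6$ over these $M$ vertices is at most $-6\chi(\Sigma)$. Hence at least $(M+6\chi(\Sigma))/4$ vertices are small.

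If $\Sigma$ is closed, all small vertices are good. Suppose that $\Sigma$ is a disk, and let $v$ be small but not good. The cycle $w_0vw_k$ bounds a disk $D_v$ with $w_1$ in its interior. By \eqref{eq-euler} for $D_v$, some interior vertex of $D_v$ has degree at most $5$, and this vertex is good. If the boundary of $K$ has at least five vertices, then the edges $w_0w_k$ for different $v$ are distinct interior edges and do not cross. The disks $D_v$ then have disjoint interiors. So the number of small vertices which are not good exceeds the number of good ones by at most $4$. This proves the first claim.

Let $\Lambda$ be the $1$-skeleton of $K$ together with all missing edges between vertices of $Z$. Cap off the boundary of $\Sigma$ and add $\binom{14}{2}$ handles. The embedding of the $1$-skeleton extends to an embedding of $\Lambda$ in the resulting closed surface. By Lemma \ref{lem-obstructed}, the number of obstructed small vertices outside $Z$ is bounded in terms of $\Sigma$. So for $N$ large there is a good vertex $v\notin Z$ which is not obstructed, and which is not joined to $Z$ by a boundary edge. If $v$ is on the boundary, it follows that $w_0w_k$ is not in $\Lambda$.

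Consider the edges $w_aw_b$ of $\Lambda$ with $b-a\geq2$ and $(a,b)\neq(0,k)$. No two of them interleave, since $v$ is not obstructed. If there is no such edge, put $j=1$. Otherwise take one with $b-a$ minimal and put $j=a+1$. An edge of this kind at $w_j$ would be shorter than $w_aw_b$ or would interleave with it, so there is none. Thus no new edge determined by $v$ and $w_j$ lies in $\Lambda$, and we have the required reduction.
\end{proof}

\begin{thm}\label{thm-fg}
The group $\PIP(\Sigma)$ is finitely generated.
\end{thm}

\begin{proof}
Take $N$ as in Proposition \ref{prop-room}, at least $5$ and at least the height of $\Sigma$. Let $K$ have height greater than $N$, and let $K\to K_1$ and $K\to K_2$ be reductions at $v_1$ and $v_2$. Let $Z$ consist of $v_1$, $v_2$ and their neighbors, and let $K\to K_3$ be the reduction given by the proposition, at a vertex $v_3$.

For $i=1,2$, the vertices $v_i$ and $v_3$ are distinct and nonadjacent, so their stars have no triangle in common. The two reductions also have no new edge in common. Therefore each can be performed after the other, and both orders give the same marked triangulation. This is a common lower neighbor of $K_i$ and $K_3$. So $K_3$ lies in the mutual link of $K_1$ and $K_2$, and the descending link of $K$ is connected.

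By Lemma \ref{lem-peak}, the graph $X_{\leq N}$ is connected. Lemma \ref{lem-action} finishes the proof.
\end{proof}

\section{Generators and simplicity for the sphere}\label{sec-sphere}

Let $G=\PIP(S^2)$, acting on $\BR^3$, and let $\Gamma$ be the subgroup generated by $\GL_3(\BZ)$ and $\mu$. A \emph{marking} of a triangulated sphere $K$ is now a PIP map $C(K)\to\BR^3$. Two markings are \emph{equivalent} if they differ by postcomposition with an element of $\Gamma$. We will assign to every $K$ an equivalence class of markings, compatibly with all PIP maps. This will force $G=\Gamma$.

\subsection{Some elements of $\Gamma$}
Let $J\leq G$ be the subgroup of maps which commute with translations in the direction $e_3$. Its elements are the maps
\[ (x,y,z)\mapsto(g(x,y),\,z+f(x,y)), \]
where $g\in\PIP(S^1)$ and $f$ is a continuous function which is integral linear on the cones of some fan. The first half of the next proof recalls the known case of the circle.

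\begin{lem}\label{lem-J}
We have $J\leq\Gamma$.
\end{lem}

\begin{proof}
Let $\Gamma_1\leq\PIP(S^1)$ be generated by $\GL_2(\BZ)$ and $\mu_1(x,y)=(x+\max(0,y),y)$. An \emph{arc} is a triple $(u,v,w)$ in $\BZ^2$ such that $\{u,v\}$ and $\{v,w\}$ are bases and $u,w$ lie on opposite sides of $\BR v$. A linear map takes any arc to $(-e_2,\,e_1,\,ae_1+e_2)$ for some $a\in\BZ$, and then $\mu_1^{-a}$ takes it to $(-e_2,e_1,e_2)$. So any arc is carried to any other by an element of $\Gamma_1$ which is linear on its two cones. The twist along $(-e_1,e_2,e_1)$ is $\mu_1$. Hence $\Gamma_1$ contains the twists along all arcs.

The PIP maps supported in the upper half-plane form a copy of $F$ \cite[\S 7]{CFP96}. Its two standard generators are the twists along $(-e_1,e_2,e_1)$ and $(e_2,e_1+e_2,e_1)$, so this copy lies in $\Gamma_1$. Any $g\in\PIP(S^1)$ agrees with a linear map on some arc. After multiplying by the inverse of this linear map and conjugating by $\Gamma_1$, it is the identity on the lower half-plane. Thus $\Gamma_1=\PIP(S^1)$, and $\PIP(S^1)\times\id\leq\Gamma$.

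It remains to treat the shears $z\mapsto z+f(x,y)$. Choose a unimodular fan on whose cones $f$ is linear. Then $f$ is an integral combination of functions which are $1$ on one primitive generator and $0$ on the others. Each of these is supported on an arc, so it is a $\Gamma_1$-translate of $\max(0,y)$. The shear by $\max(0,y)$ is conjugate to $\mu$ by a permutation matrix.
\end{proof}

A \emph{linear embedding} of a wheel $W$ is an injection $C(W)\to\BR^3$ which is linear on each cone and sends the vertices of each triangle to a basis of $\BZ^3$. The \emph{bipyramid} $B_k$ is the union of two copies of $W_k$ along the rim. A marking of $B_k$ is \emph{standard} if it is linear on each cone and sends the two centers to $\pm e_3$. Standard markings exist for all $k\geq3$.

\begin{lem}\label{lem-wheel}
\begin{enumerate}
\item Any two linear embeddings of $W_k$ differ by an element of $\Gamma$.
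\item Any two standard markings of $B_k$ are equivalent.
\item Suppose that a marking $m$ of $K$ restricts to a linear embedding of a subcomplex $W_4$, and that $\tau$ is a twist of this subcomplex. Then $m\tau m^{-1}\in\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), use $\GL_3(\BZ)$ to arrange that both embeddings $f,f'$ send the center to $e_3$. In each case the rim $w_1,\dots,w_k$ projects to a complete unimodular fan in $\BR^3/\BR e_3$. Define $\gamma$ to be linear on each wedge spanned by $\pm e_3$, $f(w_i)$ and $f(w_{i+1})$, with $\gamma(e_3)=e_3$ and $\gamma f(w_i)=f'(w_i)$. Then $\gamma\in J\leq\Gamma$ and $\gamma f=f'$. The same $\gamma$ proves (2), after possibly changing the sign of $e_3$.

For (3), by (1) we may assume that $m$ maps $W_4$ onto the half-space $y\geq0$, with the path of the twist going to $(-e_1,e_2,e_1)$ and the other two vertices going to $\pm e_3$. Then $m\tau m^{-1}=\mu$.
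\end{proof}

\subsection{Passing between wheels of different sizes}
Let $W$ be a wheel, viewed as one half of a bipyramid with a standard marking $s$. Let $H(W)$ be the group of PIP maps $h:W\to W$ which are the identity on the rim and satisfy $shs^{-1}\in\Gamma$. By Lemma \ref{lem-wheel}, this group does not depend on $s$, and it contains the twists of every copy of $W_4$ in a unimodular subdivision of $W$.

A wheel can absorb a triangle $t$ in two ways. If $t$ is attached along one edge of the rim, flipping this edge gives a PIP map $\alpha_t:W_k\cup t\to W_{k+1}$. If $k\geq4$ and $t$ is attached along two consecutive edges, their common vertex becomes interior of degree $3$. Undoing a starring then gives $\alpha_t:W_k\cup t\to W_{k-1}$. Both maps are the identity on the boundary.

\begin{lem}\label{lem-absorb}
Let $S=W_k\cup t\cup W_{k+1}$ be the sphere in which $t$ meets $W_k$ along one edge and $W_{k+1}$ along the other two. Absorbing $t$ into either wheel, and then applying a standard marking, gives two markings of $S$. They are equivalent. Consequently, for each map $\alpha_t:W\cup t\to W'$ as above we have $\alpha_tH(W)\alpha_t^{-1}\leq H(W')$.
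\end{lem}

\begin{proof}
The two ways of absorbing $t$ give maps $S\to B_k$ and $S\to B_{k+1}$. The resulting map $B_k\to B_{k+1}$ stars a triangle and then flips its edge $e$ on the rim. By Lemma \ref{lem-Q} it equals $\tau\beta_e$, where $\beta_e$ bisects $e$ and $\tau$ is a twist of the star of the new vertex. If $s$ is a standard marking of $B_k$, then $s'=s\beta_e^{-1}$ is a standard marking of $B_{k+1}$. Now $s'\tau\beta_e=(s'\tau s'^{-1})s$ is equivalent to $s$ by Lemma \ref{lem-wheel}(3).

For the last statement, let $W$ be either of the two wheels in $S$, and let $h\in H(W)$. Then $h$ lies in $\Gamma$ when read in the marking which absorbs $t$ into the other wheel. So it also lies in $\Gamma$ when read in the marking which absorbs $t$ into $W$. This says that $\alpha_th\alpha_t^{-1}\in H(W')$.
\end{proof}

\subsection{The graph of removable triangles}
Let $D$ be a triangulated disk with at least two triangles. A triangle $t$ is \emph{removable} in each of the following two cases:
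\begin{itemize}
\item it has two boundary edges, and we call it an \emph{ear};
\item it has one boundary edge, and the opposite vertex, called its \emph{apex}, is interior.
\end{itemize}
In both cases the remaining triangles form a disk $D-t$. A \emph{chord} is an interior edge with both ends on the boundary. If $D$ has no chord, then each boundary edge lies in a removable triangle, and these triangles are distinct.

If $D$ has a chord, then each side of it contains a removable triangle which is an ear or has its apex in the interior of that side. To see this, take a smallest disk cut off by a chord on the given side. It is either an ear or a disk without chords, and in the second case the previous observation applies to it.

Let $R(D)$ be the graph on the removable triangles in which two triangles are joined unless they have the same apex and no common edge.

\begin{lem}\label{lem-R}
The graph $R(D)$ is nonempty and connected.
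\end{lem}

\begin{proof}
We have just seen that it is nonempty. Two triangles which are not joined have the same apex $v$. Any ear, and any removable triangle with a different apex, lies in their mutual link. Suppose that there is no such triangle. Then $D$ has no chord, since one side of a chord does not contain $v$. So every boundary edge lies in a triangle with apex $v$, and $D$ is a wheel. Consecutive triangles of a wheel are joined in $R(D)$.
\end{proof}

For a triangulated disk $D$, let $W_D$ be the wheel with rim $\partial D$. We consider PIP maps $D\to W_D$ which are the identity on the boundary, modulo postcomposition with $H(W_D)$.

\begin{prop}\label{prop-disk}
There is a class $c(D)$ of such maps for every triangulated disk $D$, natural under simplicial isomorphisms, with the following properties.
\begin{enumerate}
\item If $D$ is a triangle, then $c(D)$ is represented by starring it.
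\item If $t$ is removable and $f\in c(D-t)$, then $\alpha_t\circ(f\cup\id_t)\in c(D)$.
\item If $\beta_e:D\to D_e$ bisects an interior edge $e$, then $c(D_e)\circ\beta_e=c(D)$.
\end{enumerate}
\end{prop}

\begin{proof}
We define $c(D)$ by (1) and (2), using induction on the number of triangles. By Lemma \ref{lem-absorb}, the class in (2) does not depend on $f$. By Lemma \ref{lem-R}, it is enough to compare the classes given by two triangles $t,t'$ which are joined in $R(D)$. If they share an edge, then they are both ears or they have the same apex. So there are three cases.

\textbf{Case 1: $t$ and $t'$ share no edge.} They do not have a common apex, so each remains removable when the other is removed. Put $D_0=D-t-t'$. By induction, both classes are obtained by applying a map in $c(D_0)$ and then absorbing $t$ and $t'$, in one order or the other. The two triangles are attached along different edges of the rim of $W_{D_0}$. Hence $\alpha_t$ and $\alpha_{t'}$ change different triangles, and the order does not matter.

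\textbf{Case 2: $t$ and $t'$ are ears with a common edge $e$.} Then $D=t\cup t'$. By Lemma \ref{lem-Q}, each of the two maps differs from $\beta_e$ by a twist of $W_4$. So both represent the class of $\beta_e$.

\textbf{Case 3: $t=uvx$ and $t'=wvx$ have apex $v$ and the common edge $vx$.} Each becomes an ear when the other is removed. Put $D_0=D-t-t'$, and let $o$ be the center of $W_{D_0}$. In $W_{D_0}\cup t\cup t'$, the vertex $v$ is interior with neighbors $o,u,x,w$. Absorbing the two triangles flips $vu$ or $vw$, depending on the order, and then undoes the starring at $v$. By Lemma \ref{lem-Q}, the inverse of either composition is the bisection $\beta_{ox}$ of the edge $ox$ of $W_D$, followed by a twist of the star of $v$. Such a twist defines an element of $H(W_D)$. Therefore both classes are represented by
\begin{equation}\label{eq-case3}
\beta_{ox}^{-1}\circ(f\cup\id),\qquad f\in c(D_0).
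\end{equation}

This completes the definition. We prove (3) by another induction. If some removable triangle $t$ does not contain $e$, then it is also removable in $D_e$, and (3) follows from (2) and the statement for $D-t$.

Suppose instead that every removable triangle contains $e$. There are then at most two of them, so $D$ has a chord. Both sides of the chord contain a removable triangle. Hence the chord is $e$, both triangles are ears, and $D$ is a quadrilateral. By Case 2, $c(D)$ is the class of $\beta_e$. It remains to see that $c(W_4)$ is the class of the identity. Let $W_4$ have center $v$ and rim $u,x,w,y$. By \eqref{eq-case3} and Case 2, the class $c(W_4)$ is represented by bisecting $vy$ at $o$ and then removing $v$ as the midpoint of $ox$. This map is the twist along $y,v,x$, which lies in $H(W_4)$.
\end{proof}

\subsection{Generation and simplicity}
We can now prove the remaining results of the introduction.

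\begin{thm}\label{thm-gen}
The group $\PIP(S^2)$ is generated by $\GL_3(\BZ)$ and $\mu$, and $\PIP^+(S^2)$ is generated by $\SL_3(\BZ)$ and $\mu$.
\end{thm}

\begin{proof}
Suppose that a triangulated sphere $K$ is the union of two disks $D,D'$ along their common boundary. Choose maps in $c(D)$ and $c(D')$, glue them to a map from $K$ to a bipyramid, and apply a standard marking. By the definition of $H(W)$, the equivalence class $m(D,D')$ of the resulting marking does not depend on the choices.

Let $t$ and $t'$ be triangles of $K$ with a common edge. Then $t'$ is removable in both $K-t$ and $t\cup t'$. Proposition \ref{prop-disk}(2) and Lemma \ref{lem-absorb} give
\[ m(K-t,\,t)=m(K-t-t',\,t\cup t'). \]
The right side is symmetric in $t$ and $t'$. The dual graph of $K$ is connected, so $m(K):=m(K-t,t)$ does not depend on $t$.

The class $m(K)$ is natural under simplicial isomorphisms. If $\beta_e:K\to K_e$ is a bisection, choose $t$ not containing $e$. Then Proposition \ref{prop-disk}(3) gives $m(K_e)\circ\beta_e=m(K)$. By Corollary \ref{cor-wf}, we conclude that $m(K')\circ f=m(K)$ for every PIP map $f:K\to K'$.

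Now let $g\in G$, and choose any $K$ and any $m\in m(K)$. Taking $f=m^{-1}gm$, we find that $gm=mf$ is equivalent to $m$. Thus $g\in\Gamma$.

Finally, the reflection $r=\mathrm{diag}(1,1,-1)$ commutes with $\mu$ and normalizes $\SL_3(\BZ)$. So $G=\langle\SL_3(\BZ),\mu\rangle\rtimes\langle r\rangle$, and the first factor is the orientation preserving subgroup.
\end{proof}

\begin{thm}\label{thm-simple}
The group $\PIP^+(S^2)$ is simple.
\end{thm}

\begin{proof}
Let $N$ be a normal subgroup containing some $f\neq1$. Choose an open cone $U\neq\emptyset$ with $f(U)\cap U=\emptyset$. For $a,b$ supported in $U$, we have the usual identity $[a,b]=[[a,f],b]$, so $[a,b]\in N$.

Take a unimodular cone of dimension three whose rays lie in $U$, star it, and bisect an inner edge. This produces a linearly embedded $W_4$ in $U$. By Lemma \ref{lem-wheel}(1), some $\gamma\in G$ maps the half-space $y\geq0$ onto it. Replacing $\gamma$ by $\gamma r$ if necessary, we may assume that $\gamma$ preserves orientation. Hence $N$ contains the commutator of any two elements supported in this half-space.

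The group $T=\PIP^+(S^1)\times\id$ contains a copy of $F$ supported in the half-space, and $F$ is not abelian. So $N\cap T\neq1$. Since $T$ is simple \cite{CFP96}, we get $T\leq N$. In particular, $N$ contains $\mu$ and an elementary matrix, whose conjugates generate $\SL_3(\BZ)$. By Theorem \ref{thm-gen}, $N=\PIP^+(S^2)$.
\end{proof}

Call a birational map of $(\mathbb C^*)^3$ \emph{positive} if its coordinates, and those of its inverse, are quotients of polynomials with positive coefficients. Replacing sums, products and quotients by maxima, sums and differences defines the tropicalization homomorphism from the group of positive maps to $G$.

\begin{cor}\label{cor-trop}
Tropicalization is surjective. Every element of $\PIP^+(S^2)$ is the tropicalization of a positive birational map preserving the form $dX\wedge dY\wedge dZ/XYZ$.
\end{cor}

\begin{proof}
Each matrix in $\GL_3(\BZ)$ is the tropicalization of a monomial map, which multiplies the form by its determinant. The mutation $\mu$ is the tropicalization of $(X,Y,Z)\mapsto(X(1+Y),Y,Z)$, which preserves the form. Now apply Theorem \ref{thm-gen}.
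\end{proof}

\begin{thebibliography}{BFM+16}

\bibitem[AMR99]{AMR99} D.~Abramovich, K.~Matsuki and S.~Rashid, A note on the factorization theorem of toric birational maps after Morelli and its toroidal extension, \emph{Tohoku Math. J.} 51 (1999).

\bibitem[BE89]{BE89} D.~Barnette and A.~Edelson, All 2-manifolds have finitely many minimal triangulations, \emph{Israel J. Math.} 67 (1989).

\bibitem[Bey77]{Bey77} W.~M. Beynon, Applications of duality in the theory of finitely generated lattice-ordered abelian groups, \emph{Canad. J. Math.} 29 (1977).

\bibitem[Bla13]{Bla13} J.~Blanc, Symplectic birational transformations of the plane, \emph{Osaka J. Math.} 50 (2013).

\bibitem[Bol65]{Bol65} B.~Bollob\'as, On generalized graphs, \emph{Acta Math. Acad. Sci. Hungar.} 16 (1965).

\bibitem[Bro87]{Bro87} K.~S. Brown, Finiteness properties of groups, \emph{J. Pure Appl. Algebra} 44 (1987).

\bibitem[BFM+16]{BFM+16} K.-U. Bux, M.~Fluch, M.~Marschler, S.~Witzel and M.~Zaremsky, The braided Thompson's groups are of type $F_\infty$, \emph{J. Reine Angew. Math.} 718 (2016).

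\bibitem[CFP96]{CFP96} J.~Cannon, W.~Floyd and W.~Parry, Introductory notes on Richard Thompson's groups, \emph{Enseign. Math.} 42 (1996).

\bibitem[Dan82]{Dan82} V.~I. Danilov, Birational geometry of three-dimensional toric varieties, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 46 (1982).

\bibitem[Ful93]{Ful93} W.~Fulton, \emph{Introduction to toric varieties}, Princeton University Press, 1993.

\bibitem[Mor96]{Mor96} R.~Morelli, The birational geometry of toric varieties, \emph{J. Algebraic Geom.} 5 (1996).

\bibitem[Nar22]{Nar22} S.~Nariman, PL homeomorphisms of surfaces and codimension 2 PL foliations, arXiv:2207.04936.

\bibitem[Pac91]{Pac91} U.~Pachner, P.L. homeomorphic manifolds are equivalent by elementary shellings, \emph{European J. Combin.} 12 (1991).

\bibitem[Pan99]{Pan99} I.~Pan, Une remarque sur la g\'en\'eration du groupe de Cremona, \emph{Bol. Soc. Brasil. Mat.} 30 (1999).

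\bibitem[Pnt07]{Pan07} G.~Panti, The automorphism group of falsum-free product logic, in \emph{Algebraic and proof-theoretic aspects of non-classical logics}, Springer, 2007.

\bibitem[SkW21]{SkW21} R.~Skipper and X.~Wu, Homological stability for the ribbon Higman--Thompson groups, arXiv:2106.08751.

\bibitem[SzW19]{SzW19} M.~Szymik and N.~Wahl, The homology of the Higman--Thompson groups, \emph{Invent. Math.} 216 (2019).

\bibitem[Usn06]{Usn06} A.~Usnich, Symplectic automorphisms of $\mathbb{CP}^2$ and the Thompson group $T$, arXiv:math/0611604.

\bibitem[W{\l}o97]{Wlo97} J.~W{\l}odarczyk, Decomposition of birational toric maps in blow-ups and blow-downs, \emph{Trans. Amer. Math. Soc.} 349 (1997).

\end{thebibliography}

\end{document}
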